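# An Invariance Principle and a Parabolic Harnack Inequality for Zero-Drift Walks in Degenerate Random Environments on Nilpotent Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study random walks with zero local drift in i.i.d. environments on an arbitrary infinite, finitely generated nilpotent group. The steps are bounded, but need not be nearest-neighbour or symmetric, and no ellipticity is assumed. We prove a quenched invariance principle with a deterministic hypoelliptic limit, and we show that the walk is transient exactly when the volume growth is at least cubic. For walks with holding we also prove a parabolic Harnack inequality (PHI) under a growth condition, and a quenched local limit theorem in total variation.

The theory on $\mathbb Z^d$ rests on the Aleksandrov–Bakelman–Pucci maximum principle. We replace it by an entropy estimate for occupation measures.

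## 1. Introduction

### 1.1. Background

A random walk in random environment on $\mathbb Z^d$ has *zero drift* if it is a martingale in almost every environment. For nearest-neighbour steps this means that the environment is balanced. The generator is then in non-divergence form. In general the walk is not reversible, and its invariant measure is not explicit.

Lawler [L] proved the quenched invariance principle for uniformly elliptic ergodic environments; see [PV] for diffusions. For i.i.d. environments, Guo and Zeitouni [GZ] removed the uniformity, and Berger and Deuschel [BD] removed ellipticity altogether. In this last setting Berger, Cohen, Deuschel and Guo [BCDG] proved an elliptic Harnack inequality. Berger and Criens [BC] then proved transience for $d\ge3$ and a PHI under a growth condition, which they proposed as a step towards a local limit theorem. For the uniformly elliptic local limit theorem see [DG].

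These results depend on a discrete Aleksandrov–Bakelman–Pucci (ABP) principle, cf. [KT]. It shows that the walk cannot spend much of its time in a set of small density. Its proof counts supporting hyperplanes, and it needs as many martingale coordinates as the space has dimensions.

For spatially homogeneous walks, the classical theory extends from $\mathbb Z^d$ to all nilpotent groups. This includes the central limit theorem [CR], the PHI and the local limit theorem [Al], and the classification of recurrence [VSC]. In a random environment the ABP argument stands in the way. On the Heisenberg group, for example, there are two martingale coordinates, while the volume grows like $R^4$. We know of no earlier invariance principle for zero-drift walks in random environment on this group, even under uniform ellipticity.

### 1.2. Purpose of this article

We develop the theory of non-elliptic i.i.d. zero-drift environments on every nilpotent group. The main result is Theorem 2.3: in almost every environment, the walk has the same scaling limit as a homogeneous walk with a deterministic, irreducible step law. We then prove a PHI (Theorem 2.4), a local limit theorem (Theorem 2.5) and the recurrence–transience dichotomy (Theorem 2.6).

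On $\mathbb Z^d$, Theorem 2.3 extends [BD] to all zero-drift environments of finite range. The proofs use no result from [BD, BCDG, BC].

### 1.3. Scope of the results

**Remark 1.1.** "Nilpotent" cannot be relaxed to "of polynomial growth". On the infinite dihedral group with its two involutions as steps, every environment is symmetric. A non-deterministic, uniformly elliptic i.i.d. environment there gives a one-dimensional walk of Sinai type.

**Remark 1.2.** Some growth condition is necessary for the PHI, by the example in [BC]. We allow growth $\exp(R^{1-\xi})$. For nearest-neighbour walks on $\mathbb Z^d$, [BC] allows $\exp(R^{2-\xi})$ and identifies the optimal constant. We do not recover these two refinements. We also avoid parity classes by allowing the walk to hold.

### 1.4. Proof strategy

Let $\mu$ be the normalized space-time occupation measure of the walk. We smooth $\mu$ on a geometric sequence of scales. The $\mu$-weighted local averages of the transition probabilities then form a bounded martingale, indexed by the scale. Where such an average is non-degenerate, we compare $\mu$ with solutions of the corresponding constant-coefficient equation. This bounds the entropy that $\mu$ gains between scales by the squared martingale increments, and these are summable.

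A short renormalization shows that degenerate averages can only come from very sparse sets of sites. To charge such sets, $\mu$ needs large entropy. Their contribution can therefore be absorbed, and the entropy stays bounded.

Freezing the direction of a measure that satisfies a PDE is an idea of De Philippis and Rindler [DR]; see [DMMPR] for Carnot groups. There it yields qualitative absolute continuity. For measurable coefficients on the continuous Heisenberg group, [GT] proves a Harnack inequality under a restriction on the ellipticity ratio. Substitutes for the ABP estimate have recently been found for kinetic equations with uniformly elliptic diffusion [HZ, LMM, LMMNSZ]. We do not use these works.

Several later steps adapt known ideas. The resampling argument in Section 4.1 is a variant of the proof of uniqueness of the sink in [BCDG]. The covering argument in Section 6 is that of Krylov and Safonov [KS]. As in [BC], the passage from the oscillation inequality to the PHI follows Fabes and Stroock [FS].

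### 1.5. Open directions

We leave open unbounded steps, for which a finite second moment should be the right condition. We also leave open rates of convergence and a pointwise local limit theorem on non-abelian groups.

## 2. Framework and Main Results

### 2.1. The Framework

Let $\Gamma$ be an infinite, finitely generated nilpotent group with identity $o$. Modulo its finite torsion subgroup, $\Gamma$ is a lattice in a simply connected nilpotent Lie group. We identify this Lie group with its Lie algebra $\mathfrak g$, and use the same letter for $x\in\Gamma$ and its image in $\mathfrak g$.

Write $\mathfrak g=\bigoplus_jV_j$, where $\bigoplus_{i\ge j}V_i$ is the $j$-th term of the lower central series. Fix a Euclidean norm for which the $V_j$ are orthogonal, and let $x^{(j)}$ be the $V_j$-component of $x$. The map $x\mapsto x^{(1)}$ is a homomorphism. Let $\delta_r$ act on $V_j$ by the factor $r^j$, and set
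$$D=\sum_jj\dim V_j,\qquad u\cdot_rv=\delta_{1/r}\big((\delta_ru)(\delta_rv)\big),\quad r\ge1 .$$
By the Baker–Campbell–Hausdorff formula, $u\cdot_rv$ is a polynomial in $u$, $v$ and $1/r$. At $1/r=0$ it defines a Carnot group $(\mathfrak g,\circ)$, whose Lie algebra is generated by $V_1$. For all these products the inverse of $u$ is $-u$, and translations preserve Lebesgue measure. We normalize this measure so that $\Gamma$ has one point per unit volume.

Fix a finite set $S\subset\Gamma$ that generates $\Gamma$ as a semigroup. Let $d$ be the word metric of $S\cup S^{-1}$, with closed balls $B_R(x)$ and $B_R=B_R(o)$. With $\|x\|=\max_j|x^{(j)}|^{1/j}$, we have by [G]
$$1+d(o,x)\asymp1+\|x\|,\qquad |B_R|\asymp R^D\quad(R\ge1).\tag{2.1}$$

Fix $\kappa>0$. Let $\mathcal M$ be the convex set of probability vectors $p$ on $S$ with
$$\sum_sp(s)s^{(1)}=0,\qquad\sum_sp(s)|s^{(1)}|^2\ge\kappa .\tag{2.2}$$
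The first condition is zero drift. It holds, for instance, if $p(s)=p(s^{-1})$ for all $s$. The second excludes traps such as absorbing sites. For small $\kappa$ it is automatic if $s^{(1)}\neq0$ for all $s\in S$, which on $\mathbb Z^d$ means $0\notin S$.

An *environment* is an element $\omega\in\Omega=\mathcal M^\Gamma$. Under $P^x_\omega$, the walk $X$ starts at $x$ and moves from $y$ to $ys$ with probability $\omega(y,s)$. The shifts are $(\vartheta_x\omega)(y,\cdot)=\omega(xy,\cdot)$.

**Standing Assumption 2.1.** The law $P$ of $\omega$ is i.i.d., and $P(\omega(o,s)>0)>0$ for each $s\in S$.

**Example 2.2.** At each $(x,y,z)\in\mathbb Z^3$ toss a coin once. According to its outcome, the walk moves from this site either to $(x\pm1,y,z)$ or to $(x,y\pm1,z\pm x)$, with equally likely signs. This is an environment on the Heisenberg group in which every site offers a single direction.

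We regard elements of $\mathfrak g$ as left-invariant vector fields on $(\mathfrak g,\circ)$ and set
$$A_s=\tfrac12(s^{(1)})^2+s^{(2)},\qquad L_p=\sum_sp(s)A_s,\qquad\mathcal H_p=\partial_t+L_p .$$
Let $W^p$ be the diffusion generated by $L_p$, started at $0$. It is the scaling limit of the homogeneous walk with step law $p$. On $\mathbb Z^d$ it is Brownian motion with covariance $\sum_sp(s)ss^\top$.

For space-time, put $\hat\Gamma=\Gamma\times\mathbb Z$, $\hat{\mathfrak g}=\mathfrak g\times\mathbb R$, $\hat D=D+2$ and $\hat s=(s,1)$. The dilation $\delta_r$ multiplies time by $r^2$. Under $P^{(x,t)}_\omega$ we write $\hat X_n=(X_n,t+n)$. For $y=(x,t)$ we write $\omega(y)=\omega(x,\cdot)$. The cylinders
$$K_R(x,t)=B_R(x)\times\big([t-R^2,t+R^2]\cap\mathbb Z\big),\qquad K_R=K_R(o,0),$$
are the balls of the metric $\max(d(x,x'),|t-t'|^{1/2})$. A function $u$ on $\hat\Gamma$ is *caloric* in $K$ if
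$$\mathcal L_\omega u(y):=\sum_s\omega(y,s)\big(u(y\hat s)-u(y)\big)=0,\qquad y\in K .$$

**Convention.** Constants $c,C$ may depend on $\Gamma,S,\kappa,P$ and may change from line to line. A statement indexed by $R\in\mathbb N$ holds *with overwhelming probability* (w.o.p.) if it fails with $P$-probability at most $Ce^{-R^c}$. These last constants may also depend on parameters fixed beforehand.

### 2.2. Main Results

**Theorem 2.3 (Invariance principle).** The chain $(\vartheta_{X_n}\omega)_n$ has a unique invariant probability measure $Q\ll P$, and $Q$ is ergodic. The vector $\bar p=E_Q[\omega(o,\cdot)]$ has strictly positive entries. For $P$-a.e. $\omega$, under $P^o_\omega$,
$$\big(\delta_{1/R}X_{\lfloor R^2t\rfloor}\big)_{t\ge0}\Longrightarrow W^{\bar p}\qquad(R\to\infty)$$
in the Skorokhod topology. The same conclusions hold if $P$ is merely stationary and ergodic, provided that all $\omega(x,s)$, $s\in S$, are bounded below by a positive constant.

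The last sentence extends Lawler's theorem to nilpotent groups.

Some of the next results assume $o\in S$. This can always be arranged by passing to the lazy walk. Put $z^+=(o,10R^2)$.

**Theorem 2.4 (PHI).** Let $o\in S$ and $\xi\in(0,1)$. There are $H,\zeta'>1$ such that w.o.p. every $u\ge0$ that is caloric in $K_{\zeta'R}$ satisfies
$$\max_{K_R(z^+)}u\le H\min_{K_R}u+e^{-R^{1-\xi}}\max_{K_{\zeta'R}}u .$$
In particular, the PHI holds with constant $H+1$ whenever $\max u\le e^{R^{1-\xi}}\min u$ on $K_{\zeta'R}$.

Let $\rho=dQ/dP$, and let $g_t$ be the density of $W^{\bar p}_t$.

**Theorem 2.5 (Local limit theorem).** Let $o\in S$. For $P$-a.e. $\omega$,
$$\sum_{x\in\Gamma}\Big|P^o_\omega(X_n=x)-\rho(\vartheta_x\omega)\,n^{-D/2}g_1(\delta_{1/\sqrt n}x)\Big|\longrightarrow0 .$$

**Theorem 2.6.** For $P$-a.e. $\omega$, the following holds $P^o_\omega$-a.s. If $D\le2$, some site is visited infinitely often. If $D\ge3$, every site is visited finitely often.

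Theorems 2.4 and 2.5 rely on an oscillation inequality.

**Theorem 2.7.** Let $o\in S$. There are $\gamma<1$ and an integer $\zeta>1$ such that w.o.p. every $u$ that is caloric in $K_{\zeta R}$ satisfies $\operatorname{osc}_{K_R}u\le\gamma\operatorname{osc}_{K_{\zeta R}}u$.

The basis of all these results is the following substitute for the ABP principle.

**Theorem 2.8 (Occupation estimate).** Let $\tau$ be the exit time of $\hat X$ from $K_R$. There is a constant $C_*$ such that w.o.p., for all $y\in K_R$ and all non-empty $E\subset K_R$,
$$E^y_\omega\Big[\sum_{j<\tau}\mathbf 1_E(\hat X_j)\Big]\le\frac{C_*R^2}{\log(2|K_R|/|E|)} .\tag{2.3}$$

We prove Theorem 2.8 in Section 3 and Theorem 2.3 in Section 4. Section 5 contains a quantitative homogenization estimate. Theorems 2.7 and 2.4 are proved in Sections 6 and 7, and Theorems 2.5 and 2.6 in the appendices.

## 3. Proof of the Occupation Estimate: Theorem 2.8

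### 3.1. Elementary Estimates

For $z\in\hat{\mathfrak g}$ and $r\ge1$ we use the chart $[y]_{z,r}=\delta_{1/r}(z^{-1}y)$. We write $\mathbb B_b$ for the closed Euclidean ball of radius $b$ in $\hat{\mathfrak g}$. On bounded sets, uniformly in $r\in[1,\infty]$,
$$|u\cdot_rv-v|+|v\cdot_ru-v|\le C|u| .\tag{3.1}$$

**Lemma 3.1.** Let $F=f([\,\cdot\,]_{z,r})$ with $f\in C^3(\hat{\mathfrak g})$. If $[y]_{z,r}\in\mathbb B_b$, then
$$\big|r^2\mathcal L_\omega F(y)-(\mathcal H_{\omega(y)}f)([y]_{z,r})\big|\le C(b)\|f\|_{C^3}/r .$$

*Proof.* With $w=[y]_{z,r}$ and $v=\delta_{1/r}\hat s$,
$$F(y\hat s)=f(w\cdot_rv)=f(w)+vf(w)+\tfrac12v^2f(w)+O(r^{-3}\|f\|_{C^3}),$$
where $v$ acts as a left-invariant field for $\cdot_r$. Average over $s$. The term of order $1/r$ vanishes by (2.2). The term of order $r^{-2}$ is $\mathcal H_{\omega(y)}f$, written with the fields of $\cdot_r$. These differ from the fields of $\circ$ by $O(1/r)$ in $C^1$ on bounded sets. ∎

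**Lemma 3.2.** Let $\omega\in\Omega$.

(i) For $R\ge1$, the exit time $\tau$ from $K_R(z)$ satisfies $\tau\le2R^2$, $P^z_\omega(\tau\le n)\le Cn/R^2$ and $E^z_\omega\tau\ge cR^2$.

(ii) For $x,y\in\Gamma$ and $\ell\ge1$, we have $\sum_{j<n}P^x_\omega(X_j\in B_\ell(y))\le C\ell\sqrt n$.

*Proof.* (i) The first bound is clear, and for the others we may take $R$ large. Choose a smooth $f\le1$ with $f(0)=1$ and with support so small that $F=f([\,\cdot\,]_{z,R})$ vanishes outside $K_R(z)$. Lemma 3.1 gives
$$P^z_\omega(\tau\le n)\le1-E^z_\omega F(\hat X_{\tau\wedge n})\le Cn/R^2 .$$
The lower bound on $E^z_\omega\tau$ follows.

(ii) The function $v\mapsto(\ell^2+|v-y^{(1)}|^2)^{1/2}$ on $V_1$ is convex and $1$-Lipschitz. Its Hessian is at least $c/\ell$ where $|v-y^{(1)}|\le C\ell$. Along the martingale $X^{(1)}$, its expected increments are therefore non-negative, and by (2.2) they are at least $c/\ell$ on $B_\ell(y)$. Its total expected increase is at most $E^x_\omega|X^{(1)}_n-x^{(1)}|\le C\sqrt n$. ∎

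Define the time-averaged transition probabilities
$$\omega^\ell(x,s)=\frac1\ell\sum_{j<\ell}E^x_\omega[\omega(X_j,s)] .$$
They depend only on the environment in $B_\ell(x)$.

**Lemma 3.3.** Suppose that $|b|\le1$ on $\hat\Gamma$ and that $|b(y\hat s)-b(y)|\le\eta$ for all $y$ and $s$. For every bounded stopping time $T$ and every $s\in S$,
$$\Big|E^z_\omega\sum_{j<T}b(\hat X_j)\,(\omega-\omega^\ell)(X_j,s)\Big|\le\ell\eta\,E^z_\omega T+2\ell .$$

*Proof.* By the Markov property, the term with $\omega^\ell$ is the average over $i<\ell$ of $E^z_\omega\sum_{j<T}b(\hat X_j)\omega(X_{j+i},s)$. Replacing $b(\hat X_j)$ by $b(\hat X_{j+i})$ costs at most $\ell\eta E^z_\omega T$. Shifting the summation index by $i$ costs at most $2\ell$. ∎

**Lemma 3.4.** For $x\in B_R$, let $\mathcal A_x$ be an event of probability at most $p$ that is determined by the environment in $B_\ell(x)$. The number $N$ of these events that occur satisfies
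$$P\big(N>2p|B_R|+\sqrt R\big)\le\exp\big(-\sqrt R/|B_{2\ell}|\big).$$

*Proof.* Colour $B_R$ with $q=|B_{2\ell}|$ colours so that sites of equal colour are more than $2\ell$ apart. Events of one colour are independent. Hölder's inequality gives $Ee^{N/q}\le\exp((e-1)p|B_R|/q)$. Apply Markov's inequality. ∎

### 3.2. Ellipticity on Large Scales

**Lemma 3.5.** There is $\lambda>0$ such that $P(\omega^\ell(o,s)<2\lambda)\le\exp(-\ell^{1/64})$ for all $s\in S$ and all large $\ell$.

*Proof.* Fix $s$. By (2.2), at each site $x$ there is a step $s'$ with
$$\omega(x,s')>0,\qquad s'^{(1)}\ne0,\qquad\langle x^{(1)},s'^{(1)}\rangle\ge0 .$$
Starting from $o$, always take the first such step in a fixed ordering of $S$. Along this path $|x^{(1)}|$ increases strictly, so the transition vectors found along it are i.i.d. Hence
$$P(\omega^\ell(o,s)=0)\le P(\omega(o,s)=0)^\ell .\tag{3.2}$$
For every large $\ell$ there is therefore $\alpha>0$ with
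$$P(\omega^\ell(o,s)<\alpha)\le\ell^{-65D}.\tag{3.3}$$

We claim that for large $\ell$, whatever the value of $\alpha$, (3.3) implies
$$P\big(\omega^L(o,s)<(1-1/\ell)\alpha\big)\le e^{-\ell}\le\exp(-L^{1/64}),\qquad\ell^8\le L\le\ell^{64}.\tag{3.4}$$
Let $U=\{x\in B_L:\omega^\ell(x,s)<\alpha\}$. The probability that $U$ contains $\ell$ sites at mutual distances greater than $2\ell$ is at most $(|B_L|\ell^{-65D})^\ell\le e^{-\ell}$. If it does not, then $U$ is covered by $\ell$ balls of radius $2\ell$. In that case Lemma 3.2(ii) gives
$$L\,\omega^L(o,s)\ge\sum_{j<L-\ell}E^o_\omega[\omega^\ell(X_j,s)]\ge\alpha\big(L-\ell-C\ell^2\sqrt L\big)\ge\alpha L(1-1/\ell).$$
This proves (3.4).

Since $\exp(-L^{1/64})\le L^{-65D}$ for large $L$, we can iterate along $\ell_{i+1}=\ell_i^8$. The intervals $[\ell_i^8,\ell_i^{64}]$ cover all large integers, and $\prod_i(1-1/\ell_i)>0$. ∎

Call $x$ *$\ell$-bad* if $\min_s\omega^\ell(x,s)<2\lambda$. Put $\beta=1/70$, and fix $\ell_0$ such that $2P(o\text{ is }\ell\text{-bad})\le e^{-\ell^\beta}$ for $\ell\ge\ell_0$. Call $(x,R)$ *tame* if
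$$\#\{\ell\text{-bad sites in }B_R(x)\}\le e^{-\ell^\beta}|B_R|+\sqrt R\qquad\text{for }\ell_0\le\ell\le\sqrt R .$$
Then $(x,R)$ is tame w.o.p. For $\ell\le R^{1/(4D)}$ this follows from Lemma 3.4. For larger $\ell$, a union bound shows that w.o.p. there are no bad sites in the ball.

### 3.3. Constant Coefficients

Let $\mathcal M_\lambda=\{p\in\mathcal M:\min_sp(s)\ge\lambda\}$. We use Hörmander's theorem [H] in the following form. Suppose that smooth vector fields $Z_0,\dots,Z_m$ and their brackets span the tangent space at every point. Then every distributional solution of $(Z_0+\sum_{i\ge1}Z_i^2)u=0$ in an open set $U$ is smooth, and
$$\|u\|_{C^4(K)}\le C\|u\|_{L^1(U)}\qquad\text{for compact }K\subset U .$$
The constant depends on the fields only through bounds on finitely many derivatives and on the non-degeneracy of the spanning brackets, as the proof in [K] shows. It is thus uniform over the operators $\mathcal H_p$ with $p$ in the compact set $\mathcal M_\lambda$.

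For $p\in\mathcal M_\lambda$, define a measure $\mathcal G_p$ on $\hat{\mathfrak g}$ by
$$\int\psi\,d\mathcal G_p=\int_0^\infty E\,\psi\big(-(W^p_t,t)\big)\,dt .$$
Then $\mathcal H_p\mathcal G_p=-\delta_0$, and $\mathcal G_p$ gives mass at most $T$ to $\{|t|\le T\}$. So $\mathcal G_p$ is a function that is smooth off the origin. It is bounded in $L^1_{\rm loc}(\hat{\mathfrak g})$ and in $C^4_{\rm loc}(\hat{\mathfrak g}\setminus\{0\})$, uniformly in $p$.

Let $\theta>0$ be small. *Until the end of Section 3, the constants $c,C$ do not depend on $\theta$, while $\mathsf K$ may.* Let $\mathcal T$ be the set of smooth functions supported in $\mathbb B_2$ with integral zero and $C^3$-norm at most $1$. Put $\psi^\theta=\theta^{-\hat D}\psi(\delta_{1/\theta}\,\cdot\,)$.

**Lemma 3.6.** For each $p\in\mathcal M_\lambda$ there is a smooth $\psi_p$ supported in $\mathbb B_{1/4}$, with $\int\psi_p=1$ and $\|\psi_p\|_{C^3}\le C$, that has the following property. For every smooth $\psi$ supported in $\mathbb B_2$ with $\|\psi\|_{C^3}\le1$,
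$$\psi^\theta=\mathcal H_pf+\Big(\int\psi\Big)\psi_p+\psi' ,$$
where $f$ is smooth and supported in $\mathbb B_{1/4}$, $\|f\|_{C^3}\le\mathsf K$, and $\psi'\in C\theta\,\mathcal T$.

*Proof.* Let $\chi$ be a cutoff supported in $\mathbb B_{1/4}$ and equal to $1$ on $\mathbb B_{1/8}$. Set
$$U(w)=\int\psi^\theta(v)\,\mathcal G_p((-v)\circ w)\,dv=\int\psi^\theta(w\circ(-v))\,\mathcal G_p(v)\,dv,\qquad f=-\chi U .$$
The second formula gives $\|f\|_{C^3}\le\mathsf K$. Since $\mathcal H_pU=-\psi^\theta$, we have
$$\psi^\theta=\mathcal H_pf+[\mathcal H_p,\chi]U .$$
The commutator is a first-order operator supported in the annulus $1/8\le|w|\le1/4$. Since $\psi^\theta$ is supported in $\mathbb B_{2\theta}$, the first formula gives $U=(\int\psi)\mathcal G_p+O(\theta)$ in $C^3$ on this annulus, and also in $C^4$, because Hörmander's estimate holds in every $C^k$ with the same uniformity.

Take $\psi_p=[\mathcal H_p,\chi]\mathcal G_p$. The image under $\mathcal H_p$ of a compactly supported distribution has integral zero. Applied to $\chi\mathcal G_p$, this gives $\int\psi_p=1$. Applied to $f$, it then gives $\int\psi'=0$. ∎

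### 3.4. The Entropy Estimate

**Proposition 3.7.** Let $(x,R)$ be tame and $z_0=(x,t)$. Let $\tau$ be the exit time from $K_R(z_0)$, and let
$$\mu=\frac1{E^{z_0}_\omega\tau}\sum_jP^{z_0}_\omega(\hat X_j\in\cdot\,,\ j<\tau).$$
Then $\mu(E)\log(|K_R|/|E|)\le C$ for all non-empty $E\subset K_R(z_0)$.

Theorem 2.8 follows by applying this to $K_{2R}(y)\supset K_R$ and taking a union bound over the spatial coordinate of $y$.

*Proof.* The environment is fixed throughout.

**Step 1: smoothing.** Let $r_k=\theta^{-k}$, and define $n$ by $r_n\le R<r_{n+1}$. Let $\varphi$ be a smooth probability density supported in $\mathbb B_1$ and positive in its interior. On an auxiliary space $(\mathbf P,\mathbf E)$ take independent variables $Y\sim\mu$ and $U_0,\dots,U_n\sim\varphi$. Define a Markov chain by
$$Y_{-1}=Y,\qquad Y_k=Y_{k-1}\,\delta_{r_k}U_k .$$
Then $Y_k=Y\delta_{r_k}Z_k$, where $Z_0=U_0$ and $Z_k=(\delta_\theta Z_{k-1})\cdot_{r_k}U_k$. By (3.1) and induction, $|Z_k|\le2$. For $k\ge1$, the density of $-Z_k$ is
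$$\Phi_k(w)=\mathbf E\,\varphi\big((-\delta_\theta Z_{k-1})\cdot_{r_k}(-w)\big),$$
and $\Phi_0(w)=\varphi(-w)$. Thus $\Phi_k$ is smooth and supported in $\mathbb B_2$, with
$$\|\Phi_k\|_{C^3}\le C,\qquad\Phi_k\ge c\ \text{ on }\mathbb B_{1/2}.\tag{3.5}$$

For $z\in\hat{\mathfrak g}$ put
$$\langle\psi\rangle_k=r_k^{-\hat D}\int\psi([y]_{z,r_k})\,\mu(dy),\qquad m_k(z)=\langle\Phi_k\rangle_k,\qquad J_k(z)=\sup_{\psi\in\mathcal T}\langle\psi\rangle_k .$$
Note that $\langle\psi\rangle_{k-1}=\langle\psi^\theta\rangle_k$, and that $m_k$ is the density of $Y_k$. The quantity $J_k$ measures how far $\mu$ is from uniform near $z$ on the scale $r_k$. Set
$$F_k=\frac{J_k^2}{J_k+m_k}\qquad(0/0=0).$$

Let $p_k(z)=\mathbf E[\omega(Y)\mid Y_k=z]$, which lies in $\mathcal M$. The sequence $p_k(Y_k)$, starting with $p_{-1}(Y_{-1})=\omega(Y)$, is a reversed martingale. Its increments $\Delta_j=p_{j-1}(Y_{j-1})-p_j(Y_j)$ therefore satisfy $\sum_j\mathbf E|\Delta_j|^2\le1$. Hence
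$$v_k(z):=m_k(z)\sum_{j=0}^k\theta^{k-j}\,\mathbf E\big[|\Delta_j|^2\,\big|\,Y_k=z\big]\qquad\text{satisfies}\qquad\sum_k\int v_k\le2 .\tag{3.6}$$

Finally, let $\sigma$ be the sum of the point mass at $z_0$ and the law of $\hat X_\tau$. Define $\sigma_k$ like $m_k$, with $\sigma$ in place of $\mu$. Put
$$e_k=\frac{m_k}{r_k}+\frac{r_k^2}{R^2}\,\sigma_k+m_k\mathbf 1_{\{p_k\notin\mathcal M_\lambda\}},\qquad\Sigma=\sum_{k=1}^n\mathbf P\big(p_k(Y_k)\notin\mathcal M_\lambda\big).$$
Then $\sum_{k=1}^n\int e_k\le C+\Sigma$.

**Step 2: passing to the next scale.** We claim that, pointwise in $z$ and for $1\le k\le n$,
$$J_{k-1}\le C\theta J_k+\mathcal E_k,\qquad|m_{k-1}-m_k|\le CJ_k+\mathcal E_k,\tag{3.7}$$
where $\mathcal E_k=\mathsf K(\sqrt{m_kv_k}+e_k)$.

By (3.5) we always have $J_{k-1}+m_{k-1}\le\mathsf Km_k$. So we may assume that $m_k(z)>0$ and that $p=p_k(z)$ lies in $\mathcal M_\lambda$. Apply Lemma 3.6 to $\psi\in\mathcal T$ and to $\Phi_{k-1}$, and note that $\psi_p-\Phi_k\in C\mathcal T$. It then suffices to show
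$$|\langle\mathcal H_pf\rangle_k|\le\mathcal E_k$$
for $f$ supported in $\mathbb B_{1/4}$ with $\|f\|_{C^3}\le\mathsf K$.

Write $[y]=[y]_{z,r_k}$ and $F=f([\,\cdot\,])$. Dynkin's formula and Lemma 3.2(i) give
$$\Big|\int\mathcal L_\omega F\,d\mu\Big|\le CR^{-2}\int|F|\,d\sigma .$$
Since $r_k\ge1/\theta$, the function $\mathcal L_\omega F$ vanishes unless $[y]\in\mathbb B_{1/2}$. Lemma 3.1 and (3.5) now yield
$$\Big|r_k^{-\hat D}\int(\mathcal H_{\omega(y)}f)([y])\,\mu(dy)\Big|\le\mathsf Ke_k .$$

It remains to replace $\omega(y)$ by $p$. By (3.5), the function $b_s=(A_sf)/\Phi_k$ is $\mathsf K$-Lipschitz. The error made in the replacement is the sum over $s\in S$ of
$$m_k(z)\,\mathbf E\big[b_s([Y])\,(\omega(Y,s)-p(s))\,\big|\,Y_k=z\big]=m_k(z)\sum_{j=0}^k\mathbf E\big[(b_s([Y])-b_s([Y_j]))\,\Delta_j(s)\,\big|\,Y_k=z\big].$$
Here we used $\mathbf E[\Delta_j\mid Y_j,Y_k]=0$. Since $[Y_j]=[Y]\cdot_{r_k}\delta_{\theta^{k-j}}Z_j$, we have $|[Y]-[Y_j]|\le C\theta^{k-j}$. By Cauchy–Schwarz, the error is at most $\mathsf K\sqrt{m_kv_k}$. This proves (3.7).

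**Step 3: contraction.** We deduce from (3.7) that
$$F_{k-1}\le C'\theta F_k+\mathsf K'(v_k+e_k),\tag{3.8}$$
with $C'$ independent of $\theta$. Drop the index $k$, let $C\ge1$ be the constant in (3.7), and assume $m>0$. There are three cases.

- *$CJ\le m/4$ and $\mathcal E\le m/4$.* Then $m_{k-1}\ge m/2$, so $F_{k-1}\le4C^2\theta^2J^2/m+4\mathcal E^2/m$. Moreover $J^2/m\le2F$. Since $\mathsf Ke\le m/4$, also $\mathcal E^2/m\le2\mathsf K^2v+\mathsf Ke$.
- *$CJ>m/4$.* Then $J\le(1+4C)F$. Use $F_{k-1}\le J_{k-1}\le C\theta J+\mathcal E$ together with $\mathcal E\le\theta m+\mathsf K^2v/\theta+\mathsf Ke$ and $m\le4CJ$.
- *$CJ\le m/4<\mathcal E$.* Then $F_{k-1}\le J_{k-1}\le2\mathcal E$. Also $\mathcal E\le2\mathsf K\sqrt{\mathcal Ev}+\mathsf Ke$, whence $\mathcal E\le4\mathsf K^2v+2\mathsf Ke$.

This proves (3.8). Now fix $\theta$ so that $C'\theta\le1/2$. We have $\int F_n\le\int J_n\le C$. Integrating (3.8), summing over $k$ and using (3.6), we obtain
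$$\sum_{k=0}^n\int F_k\le\mathsf K(1+\Sigma).\tag{3.9}$$

**Step 4: entropy.** Let $h_k=\int m_k\log m_k$. Fix $z$ with $m_k(z)>0$, and let $q(y)=r_k^{-\hat D}\varphi(-[y]_{z,r_k})$. This is a probability density, and $\int m_{k-1}q=m_k(z)$. Given $Y_k=z$, the density of $Y_{k-1}$ is $m_{k-1}q/m_k(z)$.

For $y$ in the support of $q$ we have $m_{k-1}(y)=\langle\Psi\rangle_k$, where the bracket is taken at $z$ and
$$\Psi(w)=\Phi_{k-1}^\theta\big((-[y]_{z,r_k})\cdot_{r_k}w\big).$$
Since $\Psi-\Phi_k\in\mathsf K\mathcal T$, it follows that $|m_{k-1}(y)-m_k(z)|\le\mathsf KJ_k(z)$. By Jensen's inequality,
$$\mathbf E\Big[\log\frac{m_{k-1}(Y_{k-1})}{m_k(z)}\,\Big|\,Y_k=z\Big]\le\log\frac{\int m_{k-1}^2q}{m_k(z)^2}\le\log\Big(1+\frac{\mathsf K^2J_k(z)^2}{m_k(z)^2}\Big)\le\mathsf K'\frac{F_k(z)}{m_k(z)} .$$
Thus $h_{k-1}-h_k\le\mathsf K'\int F_k$. Also $h_n\le\log\sup m_n\le\mathsf K-\log|K_R|$.

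For a finite set $E\subset\hat\Gamma$, the set $E\mathbb B_2$ has volume at most $C_0|E|$. Put $h=h_0+\log(2C_0|K_R|)$, which is finite. By (3.9),
$$h\le\mathsf K(1+\Sigma).\tag{3.10}$$
Let $q_E$ be the average of the uniform densities on $E\mathbb B_2$ and on $K_R(z_0)\mathbb B_2$. Gibbs' inequality $h_0\ge\mathbf E\log q_E(Y_0)$ gives
$$\mu(E)\log(|K_R|/|E|)\le h\qquad\text{for non-empty }E\subset K_R(z_0).\tag{3.11}$$
In particular $h\ge0$. It remains to bound $\Sigma$.

**Step 5: absorbing the degenerate scales.** Let $\ell_k=\lfloor\sqrt{r_k}\rfloor$ and $p_k'(Y_k)=\mathbf E[\omega^{\ell_k}(Y)\mid Y_k]$. Let $a$ be measurable with $|a|\le1$. By (3.5), the function $b(y)=\mathbf E\,a(y\,\delta_{r_k}Z_k)$ satisfies $|b(y\hat s)-b(y)|\le C/r_k$. Apply Lemma 3.3 with $T=\tau$, divide by $E^{z_0}_\omega\tau$, and take the supremum over $a$. This gives
$$\mathbf E\,|p_k(Y_k)-p_k'(Y_k)|\le Cr_k^{-1/2}.$$

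Let $\mathrm{Bad}_k$ be the set of points of $K_R(z_0)$ whose spatial coordinate is $\ell_k$-bad. If $\mathbf P(Y\in\mathrm{Bad}_k\mid Y_k)\le1/4$, then all entries of $p_k'(Y_k)$ are at least $3\lambda/2$. Markov's inequality therefore yields
$$\mathbf P\big(p_k(Y_k)\notin\mathcal M_\lambda\big)\le Cr_k^{-1/2}+4\mu(\mathrm{Bad}_k).$$

Suppose $\ell_k\ge\ell_0$. By tameness, the bad sites split into a set of density at most $e^{-\ell_k^\beta}$ and at most $\sqrt R+1$ further sites. Use (3.11) for the first set. By Lemma 3.2, each further site carries $\mu$-mass at most $C/R$. Hence
$$\mu(\mathrm{Bad}_k)\le h\,\ell_k^{-\beta}+CR^{-1/2}.$$
For every $k_0$ with $\ell_{k_0}\ge\ell_0$ we obtain
$$\Sigma\le k_0+C+4h\sum_{k>k_0}\ell_k^{-\beta}.$$
Insert this into (3.10), and choose $k_0$, independently of $R$, so that $4\mathsf K\sum_{k>k_0}\ell_k^{-\beta}\le1/2$. This bounds $h$ by a constant, and (3.11) completes the proof. ∎

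## 4. Proof of the Invariance Principle: Theorem 2.3

In the uniformly elliptic ergodic case there are no bad sites if $\lambda$ is small enough, so (2.3) holds for every $R$. Proposition 4.1 below is trivial in that case, and Sections 4.2 and 4.3 apply without change.

### 4.1. Closed Sets

Let $\mathcal R(x)$ be the set of sites that the walk can reach from $x$, including $x$. Call $A\subset\Gamma$ *closed* if $\mathcal R(x)\subset A$ for all $x\in A$.

**Proposition 4.1.** $P$-a.s., any two non-empty closed sets intersect.

*Proof.* By Borel–Cantelli, a.s. (2.3) holds for all large $R$. Apply it to $E=(\mathcal R(x)\times\mathbb Z)\cap K_R$, with the walk started at $(x,0)$. The left side is then at least $cR^2$. Therefore
$$\liminf_R\frac{|\mathcal R(x)\cap B_R|}{|B_R|}\ge c\qquad\text{for all }x .\tag{4.1}$$
So there are at most $1/c$ pairwise disjoint non-empty closed sets.

Call two sites *joined* if they can reach a common site. Call $x$ *pure* if any two sites of $\mathcal R(x)$ are joined. Every non-empty closed set contains a pure site, since otherwise we could split it repeatedly into arbitrarily many disjoint closed sets. On pure sites, being joined is an equivalence relation, and its classes are closed. Their number $N$ is finite, and it is a.s. constant by ergodicity. It suffices to prove $N=1$.

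By polynomial growth, some sequence of balls $B_{R_i}$ is a Følner sequence. Apply the mean ergodic theorem to a uniformly chosen class, and pass to a subsequence. Then a.s. every class has a density along $B_{R_i}$. The smallest density $d_*$ is a.s. constant.

Let $\Pi$ be the union of the classes of density $d_*$. By stationarity,
$$E\big[\#\{y\in B_R\cap\Pi:\ o\in\mathcal R(y)\}\big]=E\big[\mathbf 1_{\{o\in\Pi\}}\,|\mathcal R(o)\cap B_R|\big].$$
By (4.1) and Fatou's lemma, the following has positive probability: $o$ lies in a class $\mathcal C$ of density $d_*$, and
$$\mathcal P=\{y\in\mathcal C:\ o\in\mathcal R(y)\}$$
has positive upper density along $B_{R_i}$.

Suppose $N\ge2$. Then there is a self-avoiding path $o=x_0,\dots,x_k$ with steps in $S$ such that $x_k$, but no earlier site, lies in a class other than $\mathcal C$. There are countably many paths, so we may fix one that works with positive probability. Resample the environment at $x_0,\dots,x_{k-1}$, conditioned so that each step of the path has positive probability. The law of the new environment $\omega'$ is absolutely continuous with respect to $P$. Hence $\omega'$ has $N$ classes, each of density at least $d_*$.

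The $N-1$ classes of $\omega$ other than $\mathcal C$ are untouched, so each lies in a single class of $\omega'$. Some class $\mathcal C'$ of $\omega'$ therefore meets none of them. It contains no resampled site, because these sites lead to $x_k$. So $\mathcal C'$ is closed for $\omega$ as well, and its sites are pure for $\omega$. It follows that $\mathcal C'\subset\mathcal C$. Since $o\notin\mathcal C'$, in fact $\mathcal C'\subset\mathcal C\setminus\mathcal P$. Thus $\mathcal C'$ has density less than $d_*$, a contradiction. ∎

### 4.2. The Invariant Measure

Let $Q_n$ be the average over $j<n$ of the laws of $\vartheta_{X_j}\omega$ under $P\otimes P^o_\omega$. Clearly $Q_n\ll P$.

Let $A\subset\Omega$ with $P(A)\le\eta$, and put $R=\lceil L\sqrt n\rceil$. With probability at least $1-\sqrt\eta$, the set $\{x:\vartheta_x\omega\in A\}$ has density at most $\sqrt\eta$ in $B_R$. Lemma 3.2(i) and Theorem 2.8 give
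$$Q_n(A)\le\frac C{L^2}+Ce^{-R^c}+\sqrt\eta+\frac{CL^2}{\log(1/\eta)} .$$
Let $n\to\infty$, then $\eta\to0$, then $L\to\infty$. This shows that the densities $dQ_n/dP$ are uniformly integrable. A subsequence converges weakly in $L^1(P)$, and the limit is the density of an invariant probability measure $Q$.

Let $\mathcal A$ be a shift-invariant event for the chain $(\vartheta_{X_n}\omega)_n$, and put $u(\omega)=P^o_\omega(\mathcal A)$. This function is harmonic for the chain, so
$$E_Pu=E_{Q_n}u=E_Qu .$$
Under $Q$, the sequence $u(\vartheta_{X_n}\omega)$ is stationary and converges to $\mathbf 1_{\mathcal A}$. Hence $u\in\{0,1\}$ holds $Q$-a.s.

If $0<E_Qu<1$, the sets $\{x:u(\vartheta_x\omega)=0\}$ and $\{x:u(\vartheta_x\omega)=1\}$ are $P$-a.s. non-empty. They are closed and disjoint, which contradicts Proposition 4.1. We conclude:

(∗) *Every invariant event has the same probability under $P\otimes P^o_\omega$ as under $Q\otimes P^o_\omega$, and this probability is $0$ or $1$.*

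In particular $Q$ is ergodic, and Birkhoff's theorem holds, with limits given by $Q$, for the chain started from $P$. This implies uniqueness of $Q$. It also gives
$$\frac1n\sum_{j<n}\omega(X_j,\cdot)\to\bar p\quad\text{a.s.},\qquad\omega^n(o,\cdot)\to\bar p\quad P\text{-a.s.}\tag{4.2}$$
By Lemma 3.5, $\bar p\in\mathcal M_\lambda$.

### 4.3. Convergence

Fix $\omega$ for which (4.2) holds, and put $X^R_t=\delta_{1/R}X_{\lfloor R^2t\rfloor}$. By Lemma 3.2(i), the walk stays in $B_{LR}$ up to time $tR^2$ with probability at least $1-Ct/L^2$. Within $\eta R^2$ steps after any stopping time, it moves by more than $\varepsilon R$ with probability at most $C\eta/\varepsilon^2$. By (2.1), (3.1) and Aldous' criterion, $(X^R)_R$ is tight. Its limit points are continuous.

Let $f\in C_c^\infty(\mathfrak g)$. By Lemma 3.1,
$$f(X^R_t)-\sum_s\int_0^t\omega(X_{\lfloor R^2u\rfloor},s)\,A_sf(X^R_u)\,du$$
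is a martingale up to an error $O((1+t)/R)$. By (4.2), the measures $\omega(X_{\lfloor R^2u\rfloor},s)\,du$ converge to $\bar p(s)\,du$. So every limit point solves the martingale problem for $L_{\bar p}$. This problem is well posed, since the vector fields are smooth and the diffusion does not explode. ∎

## 5. A Quantitative Estimate

Call $(x,R)$ *$\varepsilon$-regular* if the following hold for $z=(x,t)$, where the choice of $t$ is irrelevant.

- **(R1)** Estimate (2.3) holds in $K_R(z)$.
- **(R2)** For all $y\in K_R(z)$, all stopping times $T$ not exceeding the exit time from $K_R(z)$, and all $f\in C^3(\hat{\mathfrak g})$,
$$\Big|E^y_\omega f([\hat X_T]_{z,R})-f([y]_{z,R})-\frac1{R^2}E^y_\omega\sum_{j<T}(\mathcal H_{\bar p}f)([\hat X_j]_{z,R})\Big|\le\varepsilon\|f\|_{C^3}.$$

This event depends only on the environment in $B_R(x)$.

**Proposition 5.1.** For each $\varepsilon>0$, the pair $(x,R)$ is $\varepsilon$-regular w.o.p.

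*Proof.* Let $\eta>0$. By (4.2), there is $\ell$ with $P(|\omega^\ell(o)-\bar p|>\eta)\le\eta$. By Lemma 3.4, w.o.p. the sites $x'$ with $|\omega^\ell(x')-\bar p|>\eta$ have density at most $3\eta$ in $B_R(x)$.

We may cut off $f$ outside a fixed ball. Dynkin's formula and Lemma 3.1 give (R2) with $\omega(X_j)$ in place of $\bar p$. Lemma 3.3 replaces $\omega$ by $\omega^\ell$, and (2.3) replaces $\omega^\ell$ by $\bar p$. The total error is at most
$$C\|f\|_{C^3}\Big(\frac\ell R+\eta+\frac1{\log(1/\eta)}\Big).$$
Choose $\eta$ small and then $R$ large. ∎

The next two lemmas are deterministic consequences of regularity.

**Lemma 5.2.** There is $\eta_0>0$ with the following property. Let $r$ be even, let (R1) hold in $K_r(z)$, and let $u\ge0$ be caloric there. If $u\ge1$ on a subset of $K_r(z)$ of density at least $1-\eta_0$, then $u\ge c$ on $K_{r/2}(z)$.

*Proof.* Started in $K_{r/2}(z)$, the walk stays in $K_r(z)$ for an expected time at least $cr^2$, and never for longer than $3r^2$. If $\eta_0$ is small, (R1) shows that at least half of the expected time is spent in $\{u\ge1\}$. So this set is hit before the exit with probability bounded below. Apply optional stopping. ∎

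**Lemma 5.3.** For each $m\ge1$ there are $L\in\mathbb N$ and $\varepsilon,c_m,r_*>0$ with the following property. Let $r\ge r_*$ be an integer, let $(x,Lr)$ be $\varepsilon$-regular, and let $u\ge0$ be caloric in $K_{Lr}(x,t)$. If $u\ge1$ on $K_r(x,t)$, then
$$u\ge c_m\quad\text{on }B_{mr}(x)\times[t-mr^2,\,t-r^2].$$

*Proof.* Choose a smooth $\phi:\mathfrak g\to[0,1]$ with $\phi(0)=1$, whose support is so small that $\phi(\delta_{1/r}\,\cdot\,)$ vanishes on $\Gamma\setminus B_r$ for large $r$. For $t'\le0$ put
$$f(v,t')=E\,\phi(v\circ W^{\bar p}_{-t'}).$$
This function is smooth up to $t'=0$ and satisfies $\mathcal H_{\bar p}f=0$. Since $V_1$ generates the Lie algebra, the support theorem [SV] shows that $W^{\bar p}_t$ has full support for every $t>0$. So $f>0$ for $t'<0$.

Write $[\,\cdot\,]=[\,\cdot\,]_{(x,t),r}$. By compactness, $f([y])\ge3c_m$ for all $y$ in the target region, for some $c_m>0$. Choose $L>m$ so large that $f([y])\le c_m$ whenever $y$ has its spatial coordinate outside $B_{Lr}(x)$ and its time coordinate in $[t-mr^2,t]$.

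Start the walk at a point $y$ of the target region. Stop it at the time $T$ when it leaves $B_{Lr}(x)$ or its time coordinate reaches $t$. In both cases $u(\hat X_T)\ge f([\hat X_T])-c_m$. Apply (R2) to a compactly supported extension of $f(\delta_L\,\cdot\,)$ from the relevant bounded region. For small $\varepsilon$ it gives $E^y_\omega f([\hat X_T])\ge2c_m$. Hence $u(y)\ge c_m$. ∎

## 6. Proof of the Oscillation Inequality: Theorem 2.7

We take $\zeta$ so large that $K_{\zeta R}$ contains all cylinders used below, together with their outer boundaries. We may assume $0\le u\le1$ on $K_{\zeta R}$. It suffices to show that $u\ge c$ on $K_R$ or $1-u\ge c$ on $K_R$.

### 6.1. Choice of Constants

Let $c_1\in(0,1)$ satisfy $\eta_0|K_{2r}|\ge c_1|K_{6r}|$ for all $r\ge1$. Choose an integer $M>36$ with
$$(1-c_1)\Big(1+\frac{73}{M-36}\Big)\le1-\frac{c_1}2 .$$
Put $\Lambda=(1-c_1/4)/(1-c_1/2)>1$. Fix $J$ such that $\Lambda^J|K_R|/3>|K_{2R}|$ for all $R$. Let $L,\varepsilon,r_*$ be given by Lemma 5.3 with $m=4M+4$.

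Let $r_0\ge2r_*+2$ be a power of $2$. Let $r_1$ be the largest power of $2$ with $(J+1)\sqrt M\,r_1\le R$. Call a site $x$ *exceptional* if, for some dyadic $r\in[r_0,r_1]$, one of $(x,r)$ and $(x,Lr/2)$ is not $\varepsilon$-regular.

We use Proposition 5.1, together with Lemma 3.4 for $Lr\le R^{1/(4D)}$ and a union bound for larger $r$. W.o.p., the number of exceptional sites in $B_{2R}$ is then at most
$$Ce^{-r_0^c}|B_{2R}|+C\sqrt R\log R .$$
Fix $r_0$ so large that w.o.p.
$$|B_{r_0}|\,(8R^2+1)\cdot\#\{\text{exceptional sites in }B_{2R}\}\le\frac{c_1}{12}|K_R| .\tag{6.1}$$

### 6.2. The Microscopic Scale

By Proposition 4.1, a.s. all sites of $B_{r_0}(x)$ can reach a common site. By (3.2) with $s=o$, they can even reach a common site $v$ with $\omega(v,o)>0$, where the walk can wait.

Hence there are $T,c_2>0$ such that the following event has probability at least $9/10$: for some $v$, the space-time walk reaches $(v,T)$ with probability at least $c_2$ from every point of $K_{r_0}(x,0)$. This event depends on the environment in a ball of fixed radius around $x$. By Lemma 3.4, w.o.p. it occurs for at least two thirds of the sites $x\in B_R$.

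For such $x$ and any $t$, one of $u$ and $1-u$ is at least $1/2$ at $(v,t+T)$. That function is then at least $c_2/2$ on $K_{r_0}(x,t)$. After possibly replacing $u$ by $1-u$, we obtain a set $Z_0\subset K_R(z^+)$ with $|Z_0|\ge|K_R|/3$ such that $u\ge c_2/2$ on $\bigcup_{y\in Z_0}K_{r_0}(y)$.

### 6.3. The Covering Argument

We construct sets $Z_j\subset K_{R+j\sqrt Mr_1}(z^+)$ such that, for a fixed $c>0$,
$$E_j:=\bigcup_{y\in Z_j}K_{r_0}(y)\quad\text{satisfies}\quad|E_j|\ge\Lambda^j|K_R|/3\quad\text{and}\quad u\ge c^{j+1}\text{ on }E_j .$$
For $j\le J$ we have $E_j\subset K_{2R}(z^+)$.

Suppose that $Z_j$ is given and $j<J$. For each $y\in Z_j$ with non-exceptional spatial coordinate, let $r(y)$ be the largest dyadic $r\in[r_0,r_1]$ such that $E_j$ has density at least $1-\eta_0$ in $K_r(y)$. It exists because $r_0$ qualifies. If $r(y)=r_1$ for some such $y$, we stop.

Otherwise $E_j$ has density less than $1-\eta_0$ in each $K_{2r(y)}(y)$. By Vitali's lemma there are points $y_i=(x_i,t_i)$, with radii $a_i=r(y_i)$, such that the cylinders $K_{2a_i}(y_i)$ are disjoint and $U=\bigcup_iK_{6a_i}(y_i)$ contains all the $K_{2r(y)}(y)$. Then
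$$|U\setminus E_j|\ge\eta_0\sum_i|K_{2a_i}|\ge c_1|U| .$$
By (6.1), $|E_j\setminus U|\le\frac{c_1}4|E_j|$. Hence
$$(1-c_1/4)|E_j|\le|E_j\cap U|\le(1-c_1)|U| .\tag{6.2}$$

Define
$$Z_{j+1}=\bigcup_iB_{6a_i}(x_i)\times[t_i-Ma_i^2,\ t_i-36a_i^2).$$
Apply Lemma 5.2 in $K_{a_i}(y_i)$, and then Lemma 5.3 with $r=a_i/2$. This gives $u\ge c^{j+2}$ on $E_{j+1}$.

Now consider a line $\{x\}\times\mathbb Z$. On it, the trace of $K_{6a_i}(y_i)$ is empty or is an interval of at most $73a_i^2$ points. This interval directly follows an interval of $(M-36)a_i^2$ points of $Z_{j+1}$. So the trace of $U$ is covered once each maximal interval of $Z_{j+1}$ is extended forward by $73/(M-36)$ times its length. Therefore
$$|U|\le\Big(1+\frac{73}{M-36}\Big)|Z_{j+1}| .$$
Together with (6.2), this gives $|E_{j+1}|\ge\Lambda|E_j|$.

By the choice of $J$, the construction stops at some $j<J$. Lemma 5.2 then bounds $u$ below by a positive constant on $K_{r_1/2}(y)$, for some $y\in K_{2R}(z^+)$. We have $r_1\ge cR$, and $y$ lies at least $5R^2$ later than every point of $K_R$. Apply Lemma 5.3 once more, with $r=r_1/2$ and a large fixed $m$. The regularity it needs holds w.o.p. at all centres in $B_{2R}$. We obtain $u\ge c$ on $K_R$. ∎

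## 7. Proof of the PHI: Theorem 2.4

We take a union bound over all centres in $K_{2R}(z^+)$ and all integer radii $r\in[R^{\xi/2},R]$. Only the spatial coordinate of the centre matters. W.o.p., Theorem 2.7 and the regularity required by Lemma 5.3 with $m=60$ then hold for all of them. We choose $\zeta'$ so that $K_{\zeta'R}$ contains all cylinders used. Let $u_*=\min_{K_R}u$.

**A polynomial bound for the minimum.** By Lemma 5.3,
$$\min_{K_{2r}(x,t-5r^2)}u\ge c\min_{K_r(x,t)}u .$$
Start from $z\in K_{2R}(z^+)$ and iterate until the radius $r'$ lies in $(R/2,R]$. The centre moves back in time by at most $5R^2/3$, so its time coordinate stays in $[4R^2,14R^2]$. One more application of Lemma 5.3 reaches all of $K_R$. Hence there are $C_1,q>0$ such that
$$\min_{K_r(z)}u\le C_1(R/r)^qu_*\qquad\text{for }z\in K_{2R}(z^+),\ R^{\xi/2}\le r\le R .\tag{7.1}$$

**The iteration.** Choose $b\in\mathbb N$ with $\gamma^b\le1/4$. For a large constant $H$, put
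$$r_k=\Big\lceil\max\Big(R^{\xi/2},\ R\,\big(2C_1/(2^kH)\big)^{1/q}\Big)\Big\rceil .$$
If $H$ is large enough, then $\zeta^b\sum_{k\le k_*}r_k\le R$, where $k_*=\lfloor cR^{1-\xi/2}\rfloor$.

Suppose that $u(z_0)>Hu_*$ for some $z_0\in K_R(z^+)$. Assume that we have found $z_k\in K_{2R}(z^+)$ with $u(z_k)\ge2^ku(z_0)$. By (7.1), $\min_{K_{r_k}(z_k)}u\le u(z_k)/2$. So the oscillation of $u$ on $K_{r_k}(z_k)$ is at least $u(z_k)/2$.

Apply Theorem 2.7 $b$ times. The oscillation on $K_{\zeta^br_k}(z_k)$ is then at least $2u(z_k)$. As $u\ge0$, this cylinder contains a point $z_{k+1}$ with $u(z_{k+1})\ge2u(z_k)$.

The points $z_k$ stay in $K_{2R}(z^+)$ for $k\le k_*$. For large $R$, therefore,
$$u(z_0)\le2^{-k_*}\max_{K_{\zeta'R}}u\le e^{-R^{1-\xi}}\max_{K_{\zeta'R}}u .\qquad∎$$

## Appendix A. Proof of Theorem 2.5

By scaling, $g_t(v)=t^{-D/2}g_1(\delta_{1/\sqrt t}v)$. Moreover $g_t(v)=\mathcal G_{\bar p}(-v,-t)$ is smooth off the origin and vanishes for $t<0$. It follows that $g_1$ decays faster than any power, and that
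$$g_t(v)\le C(\|v\|+\sqrt t)^{-D}.\tag{A.1}$$

Put $R=\sqrt n$ and $\pi(x)=\rho(\vartheta_x\omega)$. Invariance of $Q$ means that $\pi$ is a.s. an invariant measure for the walk. Furthermore, a.s.,
$$R^{-D}\sum_x\pi(x)f(\delta_{1/R}x)\to\int f\qquad\text{for all }f\in C_c(\mathfrak g).$$
Indeed, with a bounded local function in place of $\rho$, the corresponding statement is the strong law of large numbers. It extends to $L^1(P)$ by the weak $(1,1)$ maximal ergodic inequality for balls in groups of polynomial growth [N]. In particular $\pi(B_r)=O(r^D)$. Hence the measures
$$\nu^t_n(x)=\pi(x)R^{-D}g_t(\delta_{1/R}x),$$
pushed forward by $\delta_{1/R}$, converge weakly to $g_t(v)\,dv$.

Fix $\eta\in(0,1/2)$ and let $k=\lfloor\eta n\rfloor$. Write $\mathsf P$ for the transition matrix of the walk. For $A\subset\Gamma$, the function $(y,t)\mapsto\mathsf P^{k-t}(y,A)$ is caloric for $t<k$, with values in $[0,1]$.

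By Borel–Cantelli, a.s. for all large $r$ the inequality of Theorem 2.7 holds at radius $r$ around every centre in $B_{r^2}$. Iterating it, we find $\alpha>0$ such that, for all $L,\varepsilon>0$ and all large $n$,
$$|\mathsf P^k(y,A)-\mathsf P^k(y',A)|\le C(\varepsilon/\sqrt\eta)^\alpha\qquad\text{if }y\in B_{LR},\ d(y,y')\le\varepsilon R .$$
This bound is uniform in $A$. After rescaling, $\mathsf P^{n-k}(o,\cdot)$ and $\nu_n^{1-\eta}$ have the same weak limit, by Theorem 2.3. Partitioning $\mathfrak g$ into small cubes, we conclude that
$$\|\mathsf P^n(o,\cdot)-\nu_n^{1-\eta}\mathsf P^k\|_{\ell^1}\to0 .$$

Since $\pi\mathsf P^k=\pi$,
$$\sum_x\big(\nu^{1-\eta}_n\mathsf P^k-\nu_n^1\big)_+(x)\le R^{-D}\sum_y\pi(y)\,E^y_\omega\big(g_{1-\eta}(\delta_{1/R}y)-g_1(\delta_{1/R}X_k)\big)_+ .$$
The terms with $y\notin B_{LR}$ contribute at most $\nu^{1-\eta}_n(B_{LR}^c)$. This is small for large $L$, uniformly in $\eta$. For fixed $L$, the upper limit of the remaining sum tends to $0$ as $\eta\to0$, by Lemma 3.2(i) and the continuity of $g$. Both measures have total mass tending to $1$, so the negative part is small as well. ∎

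## Appendix B. Proof of Theorem 2.6

**The case $D\le2$.** Here $\mathfrak g=\mathbb R^D$, and the image of $\Gamma$ is a lattice. Under $Q\otimes P^o_\omega$, the increments of the image of the walk are stationary, ergodic and centred, and their sums satisfy a central limit theorem. In dimension one or two, such sums return to $0$ infinitely often a.s. [At, C, S].

Since the torsion subgroup is finite, some site of $\Gamma$ is visited infinitely often. This event is invariant, so (∗) transfers it from $Q$ to $P$. (Here (∗) is applied to the chain enlarged by the steps of the walk; its proof is the same.)

**The case $D\ge3$.** Let $w>0$ be smooth on $\mathfrak g\setminus\{0\}$ and homogeneous of degree $-5/2$. Put
$$V(v)=\int_0^\infty E\,w(v\circ W_t^{\bar p})\,dt .$$
By (A.1), $\int_0^\infty g_t(v)\,dt\le C\|v\|^{2-D}$. So $V$ is finite off the origin, locally integrable, positive and homogeneous of degree $-1/2$. It solves $L_{\bar p}V=-w$, and is therefore smooth off the origin.

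For $x$ far from $o$, put $R=2d(o,x)$. Start the walk at $(x,0)$, and let $T$ be its exit time from $K_{R/4}(x,0)$. Up to time $T$, the point $\delta_{1/R}X_j$ stays in a fixed compact set that avoids $0$. If $(o,R)$ is $\varepsilon$-regular, then (R2) and Lemma 3.2(i) give
$$R^{1/2}\big(E^x_\omega V(X_T)-V(x)\big)\le-c+C\varepsilon\le0$$
for small $\varepsilon$. By Proposition 5.1 and Borel–Cantelli, this holds for all $x$ outside some ball $B_{R_0}$, with $R_0=R_0(\omega)$ large.

Observe the walk at successive stopping times of this kind. Then $V$ is a supermartingale until the observed chain enters $B_{R_0}$. Up to that time the walk stays outside $B_{R_0/4}$, and at that time $V\ge cR_0^{-1/2}$. Since $V$ vanishes at infinity, a walk started far enough away avoids $B_{R_0/4}$ forever with probability at least $1/2$.

The walk leaves every ball a.s., by Lemma 3.2(ii). By the strong Markov property, it visits $B_{R_0/4}$ only finitely often. As $R_0$ may be taken arbitrarily large, the theorem follows. ∎
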